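\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\I}{{\bf I}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\sm}{\setminus}
\newcommand{\poi}{{\rm Poi}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\Large\bf The rigidity threshold is a barrier for\\[1mm] stable algorithms on random $k$-SAT}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\mn{\bf Abstract.} Consider the random $k$-SAT formula with $n$ variables and,
on average, $2^kdn/k$ clauses. Let
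$$\lambda(k)=\min_{\rho>0}\frac{\rho}{(1-e^{-\rho})^{k-1}}=\ln k+\ln\ln k+1+o(1)$$
be the constant that governs both the pure literal algorithm and the rigidity
threshold, at which typical solutions acquire frozen variables. We prove that,
for large $k$ and $d\ge\lambda(k)+\eps$, no stable algorithm finds a satisfying
assignment. This includes local algorithms and polynomials of degree $o(n)$. The
previous bound, of Bresler and Huang, was $d\ge(4.911+o(1))\ln k$, and they
conjectured that $4.911$ can be replaced by $1$. Our bound reaches the rigidity
threshold in all three terms. The reason is geometric: above this threshold
every cluster of solutions, however exceptional, is covered by $k^2$ Hamming
balls of radius $n(\ln k)^6/k$. For approximate solutions, a simple local
algorithm shows that the bound on $d$ is sharp up to an additive $1+o(1)$.

\section{Introduction}

A $k$-SAT formula is a conjunction of clauses, each of which is a disjunction of
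$k$ literals on distinct Boolean variables. The random formula $F=F(n,p\,;k)$ on
$n$ variables contains each of the $2^k\binom nk$ clauses independently with
probability $p$. We measure its density by
$$d=p\binom{n-1}{k-1}.$$
The expected number of clauses is $2^kdn/k$. Under a fixed assignment, $d$ is the
expected number of clauses whose only true literal is on a given variable.

The existence of solutions is now well understood. Ding, Sly and Sun \cite{DSS}
located the satisfiability threshold for large $k$, at $d=(1+o(1))k\ln2$.
Carenini \cite{Car} proved that a limiting threshold exists for every $k$. The
known algorithms stop much earlier. Kim \cite{K1,K2} used Poisson cloning to
analyze the pure literal algorithm and the core it leaves. For $k\ge3$ that
algorithm succeeds with high probability (whp) when the mean literal degree
$2^{k-1}d$ is below
$$\lambda(k):=\min_{\rho>0}\frac{\rho}{(1-e^{-\rho})^{k-1}}=\ln k+\ln\ln k+1+o(1),$$
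and fails whp when it is above. The best published guarantee for large $k$ is due
to Coja-Oghlan \cite{CO}, whose algorithm succeeds for $d\le(1-o(1))\ln k$.

Two explanations have been offered for the gap. The first is the clustering of
the solution space \cite{KMRSZ,AC}. The second, proposed by Zdeborov\'a and
Krzakala \cite{ZK}, is the appearance of frozen variables. Given a solution, call
a variable white once every clause in which it supplies the only true literal
contains another white variable. For a planted solution, the fraction of
variables that never become white is the largest root of $q=1-e^{-dq^{k-1}}$.
This root is positive exactly when $d\ge\lambda(k)$, so Kim's constant reappears
as the {\em rigidity threshold}. The calculations of Budzynski and Semerjian
\cite{BS} for hypergraph bicoloring indicate that clustering and rigidity differ
only in the constant term of $\ln k+\ln\ln k+O(1)$. Both transitions describe
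typical solutions, however, and algorithms need not find typical ones.
Braunstein et al.\ \cite{BDSZ} predict, again for bicoloring, that exceptional
unfrozen solutions survive far beyond the rigidity threshold.

Rigorous barriers come from the overlap gap method of Gamarnik and Sudan
\cite{GS}, which applies to algorithms that are stable under small changes of the
input. Bresler and Huang \cite{BH} proved that low degree polynomials fail for
$d\ge(\kappa^*+o(1))\ln k$, where $\kappa^*\approx4.911$. They conjectured that
$\kappa^*$ can be replaced by $1$, and explained why their method cannot go below
about $1.716$. Huang and Sellke \cite{HS} extended the result to degree $o(n)$ and
to any constant success probability.

We prove that stable algorithms fail above the rigidity threshold itself. Call an
assignment a {\em near-solution} if it violates at most $n/k^2$ clauses. Let
$F^\xi$ be obtained from $F$ by resampling the presence of each possible clause
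independently with probability $\xi$.

\begin{thm}\label{main}
For every $\eps>0$ there is $k_0$ such that the following holds for fixed
$k\ge k_0$, fixed $d\ge\lambda(k)+\eps$ and large $n$. Let $\A$ be any map from
formulae to assignments, and let $4k^2/n\le\xi\le k^{-2}$. The probability that
$\A(F)$ and $\A(F^\xi)$ are near-solutions of $F$ and $F^\xi$, respectively, and
differ in at most $n/k^2$ variables, is at most $\exp(-\xi n/(15k^3))$.
\end{thm}

The theorem extends to randomized algorithms by using the same random seed for
both formulae.

\begin{cor}\label{alg}
Let $k$ and $d$ be as in Theorem \ref{main}, and let $n\to\infty$.

\noindent{\rm(a)} Suppose that, for some $\xi=\xi(n)\le k^{-2}$ with
$\xi n\to\infty$, the expected Hamming distance between $\A(F)$ and $\A(F^\xi)$
is $o(n)$. Then the probability that $\A(F)$ is a near-solution tends to $0$.

\noindent{\rm(b)} Let $f=(f_1,\dots,f_n)$ be polynomials of degree $o(n)$ in the
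clause indicators of $F$, with $E\|f\|_2^2=O(n)$. With probability tending to
$1$, there is no near-solution $x\in\{-1,1\}^n$ such that $x_vf_v\ge1$ for all
but $n/(4k^2)$ variables $v$.
\end{cor}

Part (a) covers {\em local algorithms}, which compute each variable from its
neighborhood of bounded radius and from independent random labels on the
variables. Part (b) proves the conjecture of Bresler and Huang for $F(n,p\,;k)$.
(They fix the number of clauses, and let the polynomial err on a fraction of
order $1/k$ of the variables instead of $k^{-2}/4$.)

Behind these results is a statement about all solutions. Join two near-solutions
if they differ in at most $n/k^2$ variables, and call the connected components
{\em clusters}.

\begin{thm}\label{thin}
Let $k$ and $d$ be as in Theorem \ref{main}. Whp, every cluster is covered by
$k^2$ Hamming balls of radius $n(\ln k)^6/k$.
\end{thm}

The next theorem shows that the term $\ln\ln k$ in the bound cannot be improved.

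\begin{thm}\label{local}
For every $\eps>0$ and large $k$, if $d$ is fixed and
$\ln k\le d\le\ln k+\ln\ln k-\eps$, then a local algorithm finds a near-solution
whp.
\end{thm}

We do not prove here that an algorithm attains the constant term $1$, and our
results say nothing about unstable algorithms.

The constant arises as follows. Put $N=n/(k\ln k)$ and
$d=\ln k+\ln\ln k+1+\eps$, and try to flip $aN$ variables of a solution. There
are about $\exp(aN(d-\eps-\ln a))$ choices. Each gives a solution with
probability about $\exp(-N(da-a^2/2))$. These two factors alone cannot give a
constant term below $2-\ln2$. But along a path of solutions the variables are
flipped a few at a time. The clauses that contain two of them act as a $2$-SAT
formula, and its implications must be nearly acyclic. This has probability at
most about $\exp(-N(a^2/2-a\ln(1+a)))$. The product of the three factors is at
most $\exp(N(1-\eps a))$. Most of the proof deals with paths that flip the same
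variables repeatedly, or use other variables to break cycles.

We take two ideas from earlier work. Counting the distinct restrictions of many
assignments to a random clause comes from \cite{BH}. The use of a reversible
chain of formulae, with Lemma \ref{chain}, comes from \cite{HS}. Our
straightening of paths is an approximate form of the fact that components of
$2$-SAT solution spaces are geodesic \cite{GKMP}.

\mn{\bf Convention:} The letters $C$ and $c$ denote absolute positive constants.
The symbol $o(1)$ denotes a quantity that is arbitrarily small when $k$ is large
in terms of the other constants and $n$ is large in terms of $k$.

\medskip
Section \ref{model} introduces a Poisson model that contains a whole chain of
formulae, together with an estimate for random digraphs. The Main Lemma is proved
in Section \ref{exit}, and the theorems in Section \ref{proofs}.

\section{Poisson Clock Model and Acyclic Digraphs}\label{model}

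{\bf Poisson Clock Model:} From now on
$$L=\ln k,\qquad N=\frac n{kL}.$$
For a set $A$, we write $\#A$ for its cardinality and $|A|=\#A/N$ for its
{\em mass}. The {\em distance} between sets $A$ and $A'$ is $|A\sd A'|$.

Let $V$ be the set of variables. Let $\Gamma$ be a linearly ordered set of at
most $2k^2n$ further elements, called the {\em clock}; it may be empty. Fix $\mu$
with $k/n\le\mu\le(k+1)/n$. The random set $\I$ consists of a uniform $k$-subset
of $V$ together with each clock element, independently, with probability
$1-e^{-\mu}$.

A {\em constraint} is a pair $(I,\pi)$ with $\pi\subseteq I\subseteq V\cup\Gamma$.
The random system $\Phi$ contains, independently for each constraint, a Poisson
number of copies with mean
$$\frac{dn}k\Pr[\I=I]=dLN\Pr[\I=I].$$
A set $y$ {\em violates} $(I,\pi)$ if $y\cap I=\pi$. A {\em state} is a set
$y\subseteq V\cup\Gamma$ such that $y\cap\Gamma$ is an initial segment. It is
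{\em good} if it violates at most $2n/k^2$ copies in $\Phi$. Two states are
{\em adjacent} if they differ in at most $2n/k^2$ elements. Thus adjacent states
are at distance $o(1)$.

For an empty clock, $\Phi$ is a random $k$-SAT formula with repetitions. With a
clock, it will encode a formula that is gradually resampled.

Let $\I^*$ contain each element of $V\cup\Gamma$ independently with probability
$1-e^{-k/n}$. Then $\I^*$ misses a set $A$ with probability $e^{-|A|/L}$.

\begin{lem}\label{sample}
For large $k$ and $n$ the following hold.

\noindent{\rm(a)} $\Pr[\I\cap A\ne\emptyset]\ge1-e^{-|A|/L}$.

\noindent{\rm(b)} If $|A|\le L^6$, then $\I\cap A$ and $\I^*\cap A$ are within
total variation distance $k^{-1/2}$.

\noindent{\rm(c)} If $|S|\le L^{1/2}$ and $v,w\in S$ are distinct, then
$\Pr[\I\cap S=\{v,w\}]=(1+o(1))(k/n)^2$. Given this event, $\I$ meets a set $A$
disjoint from $S$ with probability at most $2|A|/L$.

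\noindent{\rm(d)} If $|A|\ge10L^2$, then $\Pr[\#(\I\cap A)\le2]\le k^{-4}$. This
also holds conditionally on the event in {\rm(c)}.
\end{lem}

\pf Parts (a) and (c) are direct counts. For (b), replacing the $k$-subset by $k$
independent variables costs at most $k^2/n$. Poisson approximation then costs at
most $k(|A|/(kL))^2$, and the change of clock rate at most $|A|/(kL)$. For (d),
Hoeffding's comparison with sampling with replacement gives
$E\,2^{-\#(\I\cap A)}\le e^{-(5-o(1))L}$. Now apply Markov's inequality. \qed

We use the Poisson tail bounds
\begin{equation}\label{tails}
\Pr[\poi(x)\le t]\le\theta^{-t}e^{-(1-\theta)x}\quad(0<\theta<1),\qquad
\Pr[\poi(x)\ge t]\le(ex/t)^t.
\end{equation}

\begin{lem}\label{chain}
Let $Y_0,Y_1,\dots$ be a stationary reversible Markov chain. Let $E$ be a
symmetric set of pairs with $\Pr[(Y_0,Y_1)\in E]=q$. For even $K$, the
probability that $(Y_{t-1},Y_t)\in E$ for all $1\le t\le K$ is at least $q^K$.
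\end{lem}

\pf The transition operator restricted to $E$ is a self-adjoint operator $T$. The
probability equals $\langle1,T^K1\rangle$. By Jensen's inequality for the spectral
measure, this is at least $\langle1,T1\rangle^K$. \qed

\mn{\bf Acyclic Digraphs:} A {\em $\delta$-sweep} of a digraph is an ordered
partition of its vertices into parts of size at most $\delta N$, such that at
most $\delta N$ arcs lead from a part to a later part. The probability that a
random digraph is acyclic is known precisely \cite{RRW}. We need a robust upper
bound.

\begin{lem}\label{dag}
For every $a_0\ge1$ and all sufficiently small $\delta>0$, the following holds for
$a\le a_0$ and large $N$. Suppose the ordered pairs of $aN$ vertices carry
independent Poisson numbers of arcs, with means at least $(1-\delta)/N$. Then the
digraph has a $\delta$-sweep with probability at most
$$\exp\big(N(1+a\ln(1+a)-a^2/2)\big).$$
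\end{lem}

\pf We may assume that all means equal $(1-\delta)/N$. First consider arcs of mean
$x/N$, where $x\le1$. In an acyclic digraph, let the height of a vertex be the
length of a longest path starting there. Each vertex of positive height chooses
an out-neighbor of height one less. These choices form a rooted forest, which
determines the heights. No arc leads from a vertex to one of equal or greater
height, and this excludes at least $\binom{aN}2$ ordered pairs. Each vertex
chooses at most one out-neighbor, so summing over forests gives
\begin{equation}\label{acyc}
\Pr[\mbox{acyclic}]\le(1+a)^{aN}\exp(-xa^2N/2+a).
\end{equation}

Put $\theta=1/(8a_0^2)$ and $\zeta=1/(8\ln(1/\theta))$, and take
$\delta\le\min\{\theta,\zeta/2\}$. Let $E$ be the event that deleting at most
$\zeta N$ arcs makes the digraph acyclic. On $E$, deleting each arc independently
with probability $\theta$ leaves an acyclic digraph with probability at least
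$\theta^{\zeta N}$. Applying (\ref{acyc}) with $x=(1-\delta)(1-\theta)$, we get
$$\Pr[E]\le\exp\big(N(1/4+a\ln(1+a)-a^2/2)+a\big).$$

Suppose there is a $\delta$-sweep but $E$ fails. Ignoring directions, take a
maximal forest among the arcs inside the parts. Deleting all other arcs inside
parts, and all arcs that lead to later parts, leaves an acyclic digraph. So at
least $\zeta N/2$ further arcs lie inside the components of the forest, and these
components have size at most $\delta N$. The expected number of forests in the
digraph is at most $(1+2a)^{aN}$. For a given forest, the number of further arcs
inside its components is Poisson with mean at most $a\delta N$. This case
therefore has probability at most
$$(1+2a)^{aN}(2ea\delta/\zeta)^{\zeta N/2},$$
which is at most $e^{-a_0^2N}$ for small $\delta$. \qed

\section{Last-exit algorithm for clusters of the random $k$-SAT problem}\label{exit}

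\begin{lem}\label{ML} (Main Lemma)
Let $0<\eps\le1$, let $k$ be large, and let $d\ge L+\ln L+1+\eps$. For large $n$,
with probability at least $1-e^{-n/2}$, every connected set of good states is
covered by $k^2$ balls of radius $L^7$.
\end{lem}

Deleting constraints only creates more good states, so we may assume that
$d=L+\ln L+1+\eps$. Suppose that some connected set of good states has no such
cover. We extract a finite configuration from it, and then show that $\Phi$ is
unlikely to admit any configuration of this kind.

Let $\beta$ be a power of two that is large in terms of $\eps$. Put
$$\sigma=\beta^{1/3},\qquad b=\beta^7,\qquad \tau_\ell=\beta2^{\ell/3},\qquad
\rho_\ell=\beta^{0.9}2^{5\ell/6},$$
$$h=\lfloor\tfrac43\log_2L\rfloor,\qquad J=2^{3h}.$$
Next choose $\delta>0$ small enough for Lemma \ref{dag} with $a_0=2\sigma$, and
such that
\begin{equation}\label{few}
\Pr[\poi(xN)\le\delta N]\le e^{N(1-x)}\qquad\mbox{for all }x\le2b^2.
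\end{equation}
This is possible by (\ref{tails}). Put $\delta'=\delta^2/(8b)$. Finally, $k$ is
large in terms of all these constants. We have $L^4/8\le J\le L^4$ and
\begin{equation}\label{scales}
\tau_h+\rho_{h/2}=o(1)L,\qquad\rho_h\ge L^{1.1},\qquad\beta^{0.9}2^{0.7h}\le L.
\end{equation}

\mn{\bf Epochs:} There are $k$ epochs. Each {\em uses} at most $3J+1$ states of
the connected set, so at most $k^{3/2}$ states are used altogether.

At the start of an epoch, choose a state of the set at distance more than $L^7$
from all used states, and a path in the set that leads to it from a used state.
The {\em origin} of the epoch is the state that follows the last one within
distance $10L^2$ of a used state. We discard the part of the path before the
origin. In the first epoch the origin is any state of the set, and the path leads
to a state at distance more than $L^7$. The origin counts as used.

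A constraint $(I,\pi)$ is {\em available} in the epoch if
$\#(\pi\sd(y\cap I))\ge2$ for every state $y$ used in an earlier epoch. Within
the epoch we take symmetric differences with the origin, both for states and for
the patterns $\pi$. Thus the origin becomes $\emptyset$.

\mn{\bf Moves:} We build a sequence of sets $z_0=\emptyset,z_1,z_2,\dots$, called
{\em nodes}. A {\em move} uses a state $y$ on the path and an existing node $z$,
its {\em parent}. If $U$ is the union of the existing nodes, the move has
$$\mbox{{\em fresh set}}\quad S=y\sm U,\qquad
\mbox{{\em changed set}}\quad R=(y\cap U)\sd z.$$
The move partitions $S$ into {\em layers} $S^0,\dots,S^m$, possibly empty. It
creates the nodes
$$(y\cap U)\cup S^0\cup\dots\cup S^l,\qquad 0\le l\le m,$$
of which the last is $y$. A {\em plain} move has a single layer. We write $S_i$
for the layer added at $z_i$, and $U_i$ for the union of the nodes before $z_i$.

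For distinct $v,w\in S$, an {\em arc} of the move from $v$ to $w$ is an available
constraint $(I,\pi)$ with
$$I\cap S=\{v,w\},\qquad\pi=(y\cap I)\sm\{w\}.$$
It says that, with the elements outside $S$ held as in $y$, the element $v$ can
be on only if $w$ is. The copies of arcs in $\Phi$ form a digraph on $S$.

\begin{lem}\label{tri}
Let a move to $y$ have fresh set $S$ with $|S|\le2b$. Consider a piece of the
path, run in either direction, that starts at $y$, ends at $y''$, and stays
within distance $3b$ of $y$. At least one of the following holds.

\noindent{\rm(H)} For some state $y'$ on the piece, called a helper, at least
$\delta'N$ arcs in $\Phi$ have $I$ meeting $(y\sd y')\sm S$.

\noindent{\rm(P)} $|S\cap y''|\ge\sigma/2$.

\noindent{\rm(S)} There are layers $S^0,\dots,S^m$ of mass at most $2\sigma$, with
$|S^0|\le\sigma$ and $m\le|S|/\sigma+1$, such that at most $\delta N$ arcs lead
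from a layer to a later layer, and each of $S^1,\dots,S^m$ has a $\delta$-sweep.
\end{lem}

\pf Suppose (H) fails, and let $y'$ be on the piece. An arc from $S\cap y'$ to
$S\sm y'$ is violated by $y'$ unless its $I$ meets $(y\sd y')\sm S$. Since $y'$ is
good, there are at most $2\delta'N$ such arcs.

Start with $Z=S$ and walk along the piece. Whenever the current state $y'$
satisfies $|Z\sm y'|\ge\delta/2$, remove $Z\sm y'$ from $Z$. Each removed part has
mass at most $\delta$, and there are at most $4b/\delta$ parts. At the end,
$|Z\sm y''|<\delta/2$. So (P) holds if $|Z|>\sigma$.

Otherwise, put $S^0=Z$ first, followed by the removed parts in reverse order of
removal. An arc from an earlier set to a later one goes from $S\cap y'$ to
$S\sm y'$, where $y'$ is the state at which the later set was removed. There are
at most $(4b/\delta)2\delta'N=\delta N$ such arcs. Group consecutive removed parts
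into layers of mass between $\sigma$ and $2\sigma$, the last possibly smaller.
This gives (S). \qed

A move made with the layers in (S) is called {\em swept}. Its layers
$S^1,\dots,S^m$, but not $S^0$, are {\em swept layers}.

\mn{\bf Last-Exit Algorithm:} The epoch consists of steps $j=0,\dots,J-1$. The
{\em level} $\ell(j)$ is the largest $\ell\le h$ such that $2^\ell$ divides $j$.
Let $U(j)$ be the union of the nodes before step $j$. If $\ell(j)<h$, let $\Pi_j$
be the set of nodes created in the preceding $2^{\ell(j)}$ steps. If $\ell(j)=h$,
let it be the set of all existing nodes. Define
$$A_j=\Big\{y:\ |y\sm U(j)|\le\tau_{\ell(j)},\quad
\min_{z\in\Pi_j}|(y\cap U(j))\sd z|\le\rho_{\ell(j)}\Big\}.$$

\mn(a) Let $y_j$ be the state that follows the last visit of the path to $A_j$.
The first move of the step, called the {\em landing}, goes to $y_j$. Its parent
is a node of $\Pi_j$ nearest to $y_j\cap U(j)$. Its fresh and changed sets satisfy
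$$|S|\le\tau_{\ell(j)}+1,\qquad|R|\le\rho_{\ell(j)}+1.$$
Any further move of the step has parent $y_j$.

\mn(b) If $2^{\ell(j)}\ge\beta^6$, the landing is plain and the step ends. Such a
step is {\em high}.

\mn(c) Otherwise $|S|\le\beta^3+1$. Let $y^*$ be the first state after $y_j$ at
distance more than $b$ from it. Apply Lemma \ref{tri} to the landing and the piece
from $y_j$ to $y^*$. In case (S), sweep the landing; the step is {\em short}. In
case (H), make the landing plain and make a plain move to the helper; the step is
{\em helped}. In case (P), make the landing plain and go to (d).

\mn(d) Make a move to $y^*$, and apply Lemma \ref{tri} to it with the same piece
reversed. Case (P) is impossible, since $y_j$ is disjoint from the fresh set of
this move. In case (S), sweep the move; the step is {\em long}. In case (H), make
the move plain and make a plain move to the helper; the step is {\em helped}.

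\medskip
Moves other than landings have $|S|,|R|\le b+1$. An epoch has at most $L^5$ nodes,
and their union has mass at most $L^5$. So everything takes place within distance
$L^6$ of the origin, while the path ends at distance more than $L^7/2$. Hence all
the required last visits and exits exist. The origin lies in $A_0$, and
$y_j\in A_{j+1}$, so the landings advance along the path. Consequently,
\begin{equation}\label{never}
\mbox{no state used in step $j$ or later belongs to $A_j$.}
\end{equation}

\mn{\bf Extra Constraints:} Let $\pi$ be a nonempty subset of the union of the
nodes. The {\em home} of $(I,\pi)$ is the last node $z_i$ whose layer meets $\pi$.
Put $D_i=S_i$ if $S_i$ is a swept layer, and $D_i=\emptyset$ otherwise. A
constraint $(I,\pi)$ with home $z_i$ is {\em extra} if
$$\pi=y\cap I\ \mbox{ for a state $y$ used in the epoch, and }\
\pi\sd(z_i\cap I)\not\subseteq D_i.$$
Let $\Xi$ be $L^2$ times the expected number of extra constraints with $I=\I^*$.
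The next two lemmas show that $\Xi$ is large if the path often returns to old
elements.

\begin{lem}\label{cross}
For each move in some collection, with state $y$ and fresh set $S$, choose an
earlier node $z_i$ and a set $R'\subseteq U_i$. Assume that $z_i$ and all
subsequent nodes before the move agree on $R'$, and that $y$ differs from them at
every element of $R'$. Put $W=y\sm(U_i\cup S)$. If always $|R'|,|S|\le L$, then
$$\sum|R'|\min\{|W|,L\}\le C\,\Xi.$$
\end{lem}

\pf The sets $R'$, $W$ and $S$ are disjoint. With probability at least
$c|R'|\min\{|W|,L\}/L^2$, the set $I=\I^*$ meets $R'$ and $W$ and misses $S$. The
home of $(I,y\cap I)$ is then $z_i$ or a subsequent node before the move. An
element of $I\cap R'$ shows that the constraint is extra.

Moreover, $y\cap I$ differs from $z\cap I$ for every node $z$ before the move. It
differs on $W$ if $z$ precedes $z_i$, and on $R'$ otherwise. Thus different moves
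give different constraints. \qed

A {\em block of level $\ell\le h$} is a set of steps of the form
$[t2^\ell,(t+1)2^\ell)$. A state $y$ used in a step of such a block $Q$ is
{\em $\ell$-fresh} if $|y\sm U(\min Q)|>\tau_\ell$. If some state used in $Q$ is
not $\ell$-fresh, we call all steps of $Q$ {\em $\ell$-bad}.

\begin{lem}\label{bad}
For $0\le\ell\le h$, the number of $\ell$-bad steps is at most
$C\,\Xi\,\beta^{-1.8}2^{-\ell/30}$.
\end{lem}

\pf For $s<h$, call a block of level $s+1$ {\em $s$-critical} if it uses a state
that is $(s+1)$-fresh but not $s$-fresh. Call a block of level $h$
{\em $h$-critical} if it uses a state that is not $h$-fresh. Given a state that is
not $\ell$-fresh, consider the largest $s$ for which it is not $s$-fresh. This
shows that every $\ell$-bad step lies in an $s$-critical block for some
$s\ge\ell$.

Let $s<h$. Take an $s$-critical block, with halves $Q$ and $Q'$ in this order, and
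let $y$ be the state in the definition. Since $\tau_{s+1}>\tau_s$, this state is
used in $Q'$. Put $U'=U(\min Q')$. Then $|y\sm U'|\le\tau_s$, so (\ref{never})
gives
$$|(y\cap U')\sd z_i|>\rho_s\qquad\mbox{for every node $z_i$ created in $Q$}.$$
The mass of $y$ in the layers of $Q$ is at least
$$\tau_{s+1}-\tau_s\ge\kappa:=\beta^{0.9}2^{s/3}/4.$$
Let $i_0$ be the last index such that $y$ has mass at least $\kappa$ in the layers
of $Q$ from $S_{i_0}$ on. With probability at least
$e^{-\tau_s/L}(1-e^{-\kappa/L})\ge c\kappa/L$, the home of $(\I^*,y\cap\I^*)$ is
a node $z_i$ of $Q$ with $i\ge i_0$.

For each such $i$, the set $((y\sd z_i)\cap U_{i+1})\sm D_i$ has mass at least
$\rho_s-\kappa-2\sigma\ge\rho_s/2$. It is disjoint from $y\sm U_i$, whereas the
event that the home is $z_i$ depends only on $\I^*\cap(y\sm U_i)$. If $\I^*$ meets
this set, the constraint is extra. By (\ref{scales}), there is therefore an extra
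constraint with home in $Q$ with probability at least
$$c\kappa\min\{\rho_s,L\}/L^2\ge c\beta^{1.8}2^{31s/30}/L^2.$$
Different $s$-critical blocks give different homes. So these blocks contain at
most $C\Xi\beta^{-1.8}2^{-s/30}$ steps.

Now let $P$ be $h$-critical, let $y$ be the state in the definition, and put
$U'=U(\min P)$. By (\ref{never}), $|(y\cap U')\sd z_i|>\rho_h$ for every node $z_i$
before $P$. By (\ref{scales}), with probability at least $1/2$ the set $\I^*$
misses $y\sm U'$ and meets $((y\cap U')\sd z_i)\sm D_i$ for all these nodes. Then
$(\I^*,y\cap\I^*)$ is extra, and $y\cap\I^*$ differs from the restriction of
every node before $P$. Hence there are at most $2\Xi/L^2$ blocks that are
$h$-critical. They contain at most $2\Xi L^{-2/3}$ steps. Summing over
$s\ge\ell$ completes the proof. \qed

\mn{\bf Cost of an Epoch:} An element {\em flips} in a move if it lies in the
fresh or the changed set. A flip in a changed set has a {\em gap} $g\ge1$, the
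number of moves since the previous flip of the same element. Define
$$G=\frac1N\sum\ln(\beta g^2),$$
where the sum is over all flips in changed sets. Let $H$ be the number of helped
steps. The {\em charge} of a move whose fresh set has mass $a$ is
$$\chi=\left\{\begin{array}{ll}a^2+1&\mbox{if the move is plain,}\\
\sigma^2-\eps a/2&\mbox{if the move is swept.}\end{array}\right.$$

\begin{lem}\label{cost}
In every epoch, $\ \sum\chi+G-\Xi-b^3H\le-J$.
\end{lem}

\pf We first deal with long gaps. Let $2^{\ell_0}=\beta^{420}$ and
$\ell_0\le\ell\le h$. For a move in step $j$, let $R^\ell$ consist of the elements
of its changed set whose previous flip was in step $j-2^\ell$ or earlier. Let
$M_\ell$ be the sum of $|R^\ell|$ over all moves. Each step has at most three
moves, and $\ln J\le3h$, so
\begin{equation}\label{G1}
G\le C\ln\beta\sum|R|+C\sum_{\ell=\ell_0}^h\ell M_\ell.
\end{equation}

Landings of level at least $\ell/2$ contribute at most
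$CJ\beta^{0.9}2^{-\ell/12}$ to $M_\ell$. Consider the remaining moves. In a block
of level $\ell$, their changed sets have total mass at most $Cb2^\ell$. By Lemma
\ref{bad}, those in $\ell$-bad steps contribute at most
$Cb\,\Xi\beta^{-1.8}2^{-\ell/30}$.

Take a remaining move in a step that is not $\ell$-bad. Let $Q$ be its block of
level $\ell$, and let $z_i$ be the first node of $Q$. Every move in $Q$, except
the first landing, has its parent in $Q$. No element of $R^\ell$ flips in $Q$
before our move. So all nodes of $Q$ before the move agree on $R^\ell$, and its
state differs from them throughout $R^\ell$. Also $|R^\ell|\le L$ and
$|S|\le\tau_\ell/2$. The state is $\ell$-fresh, so $|W|\ge\tau_\ell/2$ in the
notation of Lemma \ref{cross}. By that lemma, these moves contribute at most
$C\Xi/\tau_\ell$.

Since $2^{\ell/60}\ge b$, we obtain $M_\ell\le C(J+\Xi/\beta)2^{-\ell/60}$. The
changed sets of all landings have total mass at most $CJ\beta^{0.9}$. Thus
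(\ref{G1}) gives
\begin{equation}\label{G2}
G\le CJ\beta^{0.9}\ln\beta+C\Xi/\beta+C\ln\beta\sum\nolimits'|R|,
\end{equation}
where $\sum'$ runs over the moves that are not landings.

We now add up, step by step, the charges, the last term of (\ref{G2}), and the
term $-b^3H$.

There are at most $J\beta^{-6}$ high steps. Together they contribute at most
$$CJ\sum_{2^\ell\ge\beta^6}2^{-\ell}\tau_\ell^2\le CJ.$$
A short step contributes at most $\sigma^2$. If it is not $0$-bad, its landing
has $a>\beta$, so it contributes at most $\sigma^2-\eps\beta/2$. A helped step
contributes at most $Cb^2-b^3\le-\beta$.

In a long step $j$, let $a$ be the mass of the fresh set of the second move. Let
$r$ be the mass of the part of its changed set in $U(j)$. The rest of that changed
set lies in the fresh set of the landing, so $a+r\ge b-2\beta^3$. The step
contributes at most
$$C\beta^6+\sigma^2-\eps a/2+C(r+2\beta^3)\ln\beta\le-\beta+Cr\ln\beta.$$
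By (P), Lemma \ref{cross} applies to these second moves with $z_i=y_j$ and
$|W|\ge\sigma/2$. Hence the sum of $r$ over long steps is at most $C\Xi/\sigma$.

Combining these bounds with Lemma \ref{bad} for $\ell=0$, we find
\begin{align*}
\sum\chi+G-b^3H\le{}&-\frac{\eps\beta}2\big(J-J\beta^{-6}-C\Xi\beta^{-1.8}\big)\\
&+J\sigma^2+CJ\beta^{0.9}\ln\beta+\frac{C\Xi\ln\beta}\sigma.
\end{align*}
For large $\beta$ the right side is at most $-J+\Xi$. \qed

\mn{\bf Proof of Main Lemma.} A {\em configuration} records the origins, layers
and changed sets in all $k$ epochs, together with a {\em shape}. The shape lists
the types of all steps and moves, the parents, the numbers and sizes of the
layers, and the move that each helper serves. There are polynomially many shapes,
with an exponent depending on $k$. We consider only configurations that the
algorithm can produce. If one is produced from $\Phi$, the following event
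$\cal E$ holds.
\begin{itemize}
\item[(i)] All used states are good.
\item[(ii)] Every swept move satisfies (S) with its recorded layers.
\item[(iii)] Every helped step satisfies (H) with its recorded move and helper.
\end{itemize}

\mn{\em Weights.} There are at most $e^{kLN}$ choices for the first origin. Each
later origin is within distance $11L^2$ of a used state, and so has at most
$e^{12L^3N}$ choices. The layers of an epoch lie in a set determined by its
origin, of size at most
$$n'=n+\lceil2L^6N\rceil.$$
This set consists of $V$ and the clock elements near the end of the origin's
initial segment.

Give a configuration the weight
$$\wt=e^{-kLN}\prod_{\rm epochs}\Big(e^{-N(12L^3+G)}
\prod_{\rm layers}e^{-3\#S_i/\beta}\binom{n'}{\#S_i}^{-1}\Big).$$
For a fixed element of a layer, the sum of $\prod(\beta g^2)^{-1}$ over all
sequences of later flips is at most $(1-2/\beta)^{-1}\le e^{3/\beta}$. Therefore
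the configurations of any one shape have total weight at most $1$. It suffices to
prove
\begin{equation}\label{goal}
\Pr[{\cal E}]\le\wt\cdot e^{-n}.
\end{equation}

\mn{\em Disjoint families.} The {\em birth constraints} of a move to $y$ are the
pairs $(I,y\cap I)$ such that $I$ meets its fresh set. In each epoch, consider the
following available constraints:
\begin{itemize}
\item the birth constraints of all moves;
\item the arcs of swept moves that lead to a later layer;
\item the arcs inside swept layers;
\item the extra constraints.
\end{itemize}
These families are disjoint. Indeed, the birth constraints and arcs of a move
have their homes among the nodes of that move, and no arc is a birth constraint.
A birth constraint, or an arc to a later layer, agrees with its home on $I$. An
arc inside a swept layer differs from its home $z_i$ only in $D_i$. So none of
them is extra.

Every constraint considered, including those in (iii), differs in at most one
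element from the restriction of a state used in its epoch. It is therefore
unavailable in later epochs. Thus families from different epochs are disjoint as
well.

Suppose that such a constraint, associated with a state $y$, is unavailable. Then
$\#(I\cap(y\sd y'))\le2$ for a state $y'$ from an earlier epoch, and
$|y\sd y'|>10L^2$. By Lemma \ref{sample}(d), for each $y$ this has probability at
most $k^{-2}$, also conditionally on $\I\cap S=\{v,w\}$. Lemma \ref{sample}(c) now
shows that, in every move to which Lemma \ref{tri} is applied, the mean number of
arcs from $v$ to $w$ is
\begin{equation}\label{arcmean}
(1+o(1))\frac{dn}k\Big(\frac kn\Big)^2=\frac{1+o(1)}N.
\end{equation}

\mn{\em Probabilities.} Let $a$ denote the mass of the fresh set of a move. By
Lemma \ref{sample}(a) and (b), the available birth and extra constraints of an
epoch have total mean at least
$$N\Big(\sum_{\rm moves}\Big(da-\frac d{2L}a^2\Big)+\Xi-o(1)\Big).$$
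Under (i), at most $6Jn/k^2$ of their copies occur. Apply (\ref{tails}) with
$\theta=1/k$. This event has probability at most
\begin{equation}\label{birth}
\exp\Big(-N\Big(\sum_{\rm moves}\Big(da-\frac d{2L}a^2\Big)+\Xi-o(1)\Big)\Big).
\end{equation}

For a swept move with layer masses $a_0,\dots,a_m$, use (\ref{few}),
(\ref{arcmean}) and Lemma \ref{dag}. The event (S) has probability at most
\begin{equation}\label{swept}
\exp\Big(N\Big(1+o(1)-\sum_{l<l'}a_la_{l'}
+\sum_{l\ge1}\big(1+a_l\ln(1+a_l)-a_l^2/2\big)\Big)\Big).
\end{equation}
The events in (\ref{birth}) and (\ref{swept}) are decreasing. They depend on
disjoint families of constraints, so they are independent.

By Lemma \ref{sample}(c), the arcs counted in (H) have total mean at most
$Cb^3N/L$. So (H) has probability at most
$$\big(Cb^3/(\delta'L)\big)^{\delta'N}\le e^{-b^3N}.$$
For different helped steps these events involve arcs with different homes or from
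different epochs, so they are independent. They are also increasing. By Harris's
inequality, $\Pr[{\cal E}]$ is at most the product of all the bounds above.

\mn{\em Comparison.} Since $n/N=kL$, a layer of mass $a_l$ satisfies
$$\frac1N\ln\binom{n'}{a_lN}\le a_l\big(d-\eps-\ln a_l+O(L^5/k)\big).$$
The error terms add up to $o(1)$ in each epoch. Apart from these, a plain move
contributes to $N^{-1}\ln(\Pr[{\cal E}]/\wt)$ at most
$$-\eps a-a\ln a+\frac d{2L}a^2+\frac{3a}\beta\le a^2+1.$$
For a swept move, $a$ is bounded and $d/L=1+o(1)$. The term $a^2/2$ from
(\ref{birth}) cancels all the quadratic terms of (\ref{swept}), leaving
$a_0^2/2$. Since $a_l\ln(1+1/a_l)\le1$, the contribution is at most
$$-\eps a+\frac{3a}\beta+\frac{a_0^2}2+2m+3\le\sigma^2-\frac{\eps a}2.$$
Thus each move contributes at most its charge. By Lemma \ref{cost},
\begin{align*}
\frac1N\ln\frac{\Pr[{\cal E}]}{\wt}
&\le kL+\sum_{\rm epochs}\Big(13L^3+\sum\chi+G-\Xi-b^3H\Big)\\
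&\le kL+k(13L^3-J)\le-kL.
\end{align*}
This is (\ref{goal}). \qed

\section{Algorithmic Barrier: Proofs of Theorems \ref{main}, \ref{thin} and \ref{local}}\label{proofs}

Put $p'=-\ln(1-p)$. Give each clause a Poisson number of copies with mean $p'$.
The clauses that occur then form $F(n,p\,;k)$. Let $Z$ be the number of copies
beyond the first, summed over all clauses. Since $p'=O(n^{1-k})$ and $k\ge3$, we
have $E\,n^Z=O(1)$. Hence
\begin{equation}\label{repeat}
\Pr[Z>n/k^2]=O(n^{-n/k^2}).
\end{equation}
We use the model of Section \ref{model} with $p'\binom{n-1}{k-1}\ge d$ in place of
$d$. An assignment is identified with its set of true variables. We may assume
$\eps\le1$. By the expansion of $\lambda(k)$, the Main Lemma applies with
$\eps/2$.

\mn{\bf Proof of Theorem \ref{thin}.} Take the clock to be empty. Outside the
event in (\ref{repeat}), every cluster is a connected set of good states. A ball
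of radius $L^7$ has Hamming radius $nL^6/k$. \qed

\mn{\bf Proof of Theorem \ref{main}.} Consider the stationary chain on formulae
with repetitions in which, at each step, every copy survives with probability
$e^{-s}$ and every clause receives $\poi(p'(1-e^{-s}))$ new copies. This chain is
reversible. The indicators that a clause is present at two consecutive times have
correlation
$$\frac{e^{p'e^{-s}}-1}{e^{p'}-1}.$$
Choose $s$ so that this equals $1-\xi$. Then $\xi/2\le s\le2\xi$. After
repetitions are ignored, two consecutive formulae have the law of $(F,F^\xi)$.

Put $r=\lfloor sn/k\rfloor$ and $\mu=s/r$. Then $k\le r\le n/k^2$, and $\mu$ lies
in the required range. Let $K$ be the least even integer with $Kr\ge k^2n$, so
that $K\le5k^3/\xi$. Take a clock of $Kr$ elements, and let $\Gamma_t$ consist of
the first $tr$ of them.

Call a constraint $(I,\pi)$ {\em active at time $t$} if
$\pi\cap\Gamma=I\cap\Gamma_t$. Read it as the clause on $I\cap V$ that is
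falsified by $\pi\cap V$. Each constraint is active on an interval of times,
possibly empty. For a given clause, the copies active at both $t$ and $t'$ have
mean $p'e^{-s|t-t'|}$. These means determine the Poisson process of intervals.
Thus the active copies form the chain just described, say $F_0,\dots,F_K$.
Furthermore, the copies violated by $x\cup\Gamma_t$ are exactly the copies in
$F_t$ violated by the assignment $x$.

Let $q$ be the probability in the theorem. By Lemma \ref{chain}, with probability
at least $q^K$ all the $\A(F_t)$ are near-solutions and consecutive ones differ in
at most $n/k^2$ variables. Unless the event in (\ref{repeat}) occurs at some time,
the sets $\A(F_t)\cup\Gamma_t$ then form a path of good states. This path runs
through a clock of mass at least $k^3L$, so $k^2$ balls of radius $L^7$ cannot
cover it. The Main Lemma gives
$$q^K\le e^{-n/2}+O(Kn^{-n/k^2})\le e^{-n/3}.$$
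The bound on $K$ completes the proof. \qed

\mn{\bf Proof of Corollary \ref{alg}.} The resampling operator is positive
semidefinite. So if an algorithm succeeds on $F$ with probability $P$, it succeeds
on both $F$ and $F^\xi$ with probability at least $P^2$. Part (a) follows from
Theorem \ref{main} and Markov's inequality.

For (b), let $D\ge1$ bound the degree, with $D/n\to0$. Let $P$ be the probability
that a near-solution as in the statement exists, and let $\A$ choose one when it
does. The Fourier expansion gives
$$E\|f(F)-f(F^\xi)\|_2^2\le2\xi D\,E\|f\|_2^2.$$
If both choices exist and differ in more than $n/k^2$ variables, then
$\|f(F)-f(F^\xi)\|_2^2\ge2n/k^2$. Hence
$$P^2\le O(\xi Dk^2)+\exp(-\xi n/(15k^3)).$$
Take $\xi=(Dn)^{-1/2}$. \qed

\mn{\bf Proof of Theorem \ref{local}.} The algorithm flips variables that break no
clause, as in \cite{CO}, but it does so in many small rounds. Put $\theta=k^{-4}$,
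$T=\lceil3Lk^3\rceil$ and $q_r=(1-r\theta)^{k-1}$.

Consider the Poisson process of intervals of $\{0,\dots,T\}$ in which the
intervals containing both $i$ and $j$ have mean $dq_{|i-j|}$. Let $f_j$ be the
probability that $j$ is the first point not covered. We claim that $f_j\ge\theta$.
This is clear for $f_0=e^{-d}$.

For $j\ge1$, condition on $j$ being uncovered, which has probability $e^{-d}$. For
$1\le u\le u'\le j$, the intervals that contain $[j-u',j-u]$ but not $j$ have mean
$d(q_{u'-u}-q_{u'})$. Put $r=\lceil k^3/\sqrt L\rceil$. For $u=1$ and
$u'=\min\{r,j\}$, this mean is $(1-o(1))dk\theta$. For $u=mr$ and
$u'=\min\{(m+1)r,j\}$ with $m\ge1$, convexity shows that it is at least
$d(q_r-q_{2r})\ge\sqrt L/2$. There are $O(L^{3/2})$ values of $m$. Harris's
inequality now gives
$$f_j\ge(1-o(1))e^{-d}dk\theta\ge(1-o(1))e^\eps\theta\ge\theta.$$

Start with all variables true. At time $j$, let $\B_v^j$ be the family of possible
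clauses whose only true literal is the positive literal $v$. Call $v$ a
{\em candidate} at the first time $j$ at which $F$ has no clause in $\B_v^j$. For
$j=0,\dots,T-1$, set each candidate of time $j$ false with probability
$\theta/f_j$. This is a local algorithm.

The history of the algorithm depends on $F$ only through the families $\B_v^j$,
each inspected up to the time at which $v$ becomes a candidate. These families are
disjoint for different $v$. Indeed, if a clause lies in $\B_v^i$ and $\B_w^j$ with
$i\le j$, then $w$ was already true at time $i$, so $w=v$. Given the history, the
remaining variables therefore become candidates independently.

Suppose that each earlier round flipped a fraction of the variables tending to
$\theta$. The times at which a clause belongs to $\B_v^i$ form an interval, and
$p\,\#(\B_v^i\cap\B_v^j)\to dq_{|i-j|}$ as $n\to\infty$. By induction and the law
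of large numbers, the fraction of candidates at time $j$ tends to $f_j$ in
probability, and the fraction flipped tends to $\theta$.

Consider a possible clause violated by the final assignment. Its positive literals
have all been flipped, and its other variables have not. Suppose it has a positive
literal, and only one of its variables, $v$, was flipped in the last round that
affected it. Then it lay in $\B_v^j$ when $v$ was a candidate, so it is absent from
$F$. In all other cases it lies in no inspected family, and either it has no
flipped variable or two of its variables were flipped in the same round. Given the
history, the number of violated clauses is thus binomial. Whp its mean is at most
$$(1+o(1))\frac{dn}k\big((1-T\theta)^k+Tk^2\theta^2\big)\le\frac n{2k^2}.$$
The theorem follows. \qed

\end{document}
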